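\documentclass[11pt]{article}

\usepackage{amsmath,amsthm}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
	\newtheorem{theorem}{Theorem}[section]
	\newtheorem{proposition}[theorem]{Proposition}
	\newtheorem{lemma}[theorem]{Lemma}
	\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
	\newtheorem{definition}[theorem]{Definition}
	\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
	\newtheorem{example}[theorem]{Example}

\newcommand{\ZFC}{\ensuremath{\mathsf{ZFC}}}
\newcommand{\CH}{\ensuremath{\mathsf{CH}}}
\newcommand{\GCH}{\ensuremath{\mathsf{GCH}}}
\newcommand{\NS}{\ensuremath{\mathsf{NS}}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\pred}{pred}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\EEE}{\mathcal{E}}
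\newcommand{\GGG}{\mathcal{G}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\YYY}{\mathcal{Y}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\ap}[1]{\langle #1 \rangle}
\newcommand{\bp}[1]{\left\lbrace #1 \right\rbrace}

\title{\textsc{Dense Ideals\\and the Size of the Continuum}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in $\ZFC$ that if the non-stationary ideal on $\omega_1$ is $\aleph_1$-dense, then $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$. This answers a question of Woodin. We also prove that if a forcing of size $\aleph_2$ adds an elementary embedding with critical point $\omega_2$, then the Continuum Hypothesis holds. More generally, dense ideals on all double successor cardinals imply $\GCH$. The same method extends the Gitik--Shelah bound on Cohen and random quotients to arbitrary ccc quotients.
\end{abstract}

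\tableofcontents

\section{Introduction} \label{sec:introduction}

A principal reason for studying generic large cardinals is that, unlike the classical ones, they can decide the size of the continuum. What they decide depends on the forcing that produces the embedding. Audrito and Steila \cite{AS} describe generic embeddings by systems of filters in the ground model, and study their critical point, strength and closure, while leaving the role of the forcing aside. Here we examine that role, and ask how much follows from the \emph{size} of the forcing alone.

A chain condition is not enough. For instance, the non-stationary ideal $\NS$ on $\omega_1$ can be $\aleph_2$-saturated while the continuum is arbitrarily large \cite{FMS}. Saturated ideals do propagate instances of $\GCH$ upwards, by the work of Jech and Prikry \cite{JP}, but an initial instance has to be assumed. The next hypothesis to consider is \emph{density}: the ideal lives on $\kappa$, and its quotient algebra has a dense subset of size $\kappa$. For a successor cardinal $\kappa$ this is the least possible size.

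Woodin \cite{Woodin} proved that $\NS$ can be $\aleph_1$-dense, and Lietz \cite{Lietz} forced this from large cardinals. Shelah \cite{Shelah86} showed that the hypothesis refutes $\CH$, and Woodin asked whether it implies $2^{\aleph_0}=\aleph_2$ (see \cite[Chp.~11]{Woodin}). Above $\omega_1$, Eskew and Hayut \cite{EH} obtained dense ideals on all successors of regular cardinals at once (see also \cite{Eskew,MS}). In these constructions $\GCH$ can be arranged to hold, but it was not known, to our knowledge, that the ideals imply it. The derivations of $\CH$ from an ideal on $\omega_2$ that we know of assume more. Either the quotient is taken to be a specific forcing such as $\Coll(\omega_1,\omega_2)$, or, as in a theorem of Woodin, the ideal is taken to be uniform, countably complete and $\aleph_1$-dense (see \cite{Foreman}).

In this paper we show that density decides the value of the continuum in both situations. First, \emph{if $\NS$ is $\aleph_1$-dense then $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$} (Theorem~\ref{thm:ns}). Second, \emph{if $\mu^+$ is the critical point of an embedding added by a forcing of size $\mu^+$, then $2^{<\mu}=\mu$} (Theorem~\ref{thm:successor}). Hence an $\aleph_2$-dense, $\aleph_2$-complete ideal on $\omega_2$ implies $\CH$, and dense ideals on all double successors imply $\GCH$. Third, \emph{a $\kappa$-complete ccc ideal on $\kappa\leq 2^{\aleph_0}$ has density at least $\min(2^\kappa,\kappa^{+\omega})$} (Theorem~\ref{thm:ccc}). Gitik and Shelah \cite{GS89,GS93} proved this when the quotient is a Cohen or a measure algebra.

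The three results have a common source. With respect to an ideal of small density, every $\kappa$-sequence of reals is continuous on a large set, so that its terms can be computed from the earlier ones. If few rules suffice for these computations, then there are few reals. The work lies in bounding the number of rules. For $\NS$ we do this with an argument of Cummings and Shelah \cite{CS}. For larger cardinals we use a stabilization argument in the spirit of Shelah's proof of club guessing \cite{Shelah94}.

The rest of Section~\ref{sec:introduction} fixes notation and collects standard facts. Section~\ref{sec:prediction} develops the method and obtains two general bounds on the continuum function. Section~\ref{sec:applications} derives the three results from them, and Section~\ref{sec:conclusions} lists what remains open.

\subsection{Notation}

Throughout, $\kappa$ is a regular uncountable cardinal. An \emph{ideal on $\kappa$} is always proper, $\kappa$-complete and contains all bounded subsets of $\kappa$. We write $I^+$ for the $I$-positive sets and $I^*$ for the dual filter, and $A\subseteq_I B$ means $A\setminus B\in I$. Forcing with $I$ means forcing with $(I^+,\subseteq_I)$. Normal ideals contain all non-stationary sets.

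A family of positive sets is \emph{dense} for $I$ if every positive set contains one of its members modulo $I$. The \emph{density} $\pi(I)$ is the least size of such a family, and $I$ is \emph{$\theta$-dense} if $\pi(I)\leq\theta$. The ideal is \emph{$\theta$-saturated} if its forcing is $\theta$-cc. The \emph{cofinality} $\cof(I)$ is the least size of a family $\YYY\subseteq I^*$ such that every set in $I^*$ includes a member of $\YYY$. By $\cf([\theta]^{<\mu})$ we denote the least size of a cofinal subset of $([\theta]^{<\mu},\subseteq)$.

Following \cite{AS}, we say that $\kappa$ is \emph{generically measurable via} $\PP$ if $\PP$ forces that there is an elementary embedding $j:V\to M$, definable in the extension, with $M$ transitive and critical point $\kappa$.

\subsection{Saturated ideals and generic embeddings}

The following facts can be found in \cite[Chp.~22]{Jech} and \cite{Foreman}. They apply in particular to $\kappa$-dense ideals.

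\begin{theorem} \label{thm:standard}
Let $I$ be a $\kappa^+$-saturated ideal on $\kappa$, let $G$ be generic for $I$, and let $j:V\to M$ be the generic ultrapower.
\begin{enumerate}
\item $M$ is well-founded and closed under $\kappa$-sequences in $V[G]$, the critical point of $j$ is $\kappa$, and $\PPP^V(\kappa)\subseteq M$.
\item If $\kappa$ is a successor cardinal, then $j(\kappa)=(\kappa^+)^V$.
\end{enumerate}
Furthermore, for each $\gamma<\kappa^+$ there is a \emph{canonical function} $f_\gamma:\kappa\to\kappa$ which represents $\gamma$ in every generic ultrapower by a normal ideal on $\kappa$.
\end{theorem}

The next two lemmas are folklore. The first says that for forcings of size $\kappa$ it does not matter whether we speak of embeddings or of ideals.

\begin{lemma} \label{lem:derived}
The following are equivalent:
\begin{enumerate}
\item $\kappa$ is generically measurable via a forcing of size at most $\kappa$;
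\item there is a normal $\kappa$-dense ideal on $\kappa$;
\item there is a $\kappa$-dense ideal on $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(2)\Rightarrow(3)$ is trivial, and $(3)\Rightarrow(1)$ follows from Theorem~\ref{thm:standard}. Assume that $\PP$ witnesses (1). For $A\subseteq\kappa$ let $h(A)$ be the boolean value of ``$\kappa\in j(A)$'', and let $J$ be the kernel of $h$. Then $J$ is a normal ideal, and it is $\kappa^+$-saturated because $\PP$ is $\kappa^+$-cc. The diagonal union of a maximal antichain of $J$ lies in $J^*$, so it is forced that $\kappa\in j(A)$ for some member $A$ of the antichain. Thus $h$ preserves maximal antichains.

It follows that for each $p\in\PP$ there is $D_p\in J^+$ such that $h(A)$ is compatible with $p$ for all positive $A\subseteq D_p$. Given $A\in J^+$, take $p\leq h(A)$. Then $h(D_p\setminus A)$ is incompatible with $p$, so $D_p\subseteq_J A$. Hence $\bp{D_p:p\in\PP}$ is dense for $J$.
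\end{proof}

\begin{lemma} \label{lem:collapse}
Let $|\PP|\leq\kappa$ and $\nu<\kappa$. If $p\in\PP$ forces that $\dot f:\nu\to\kappa$ is cofinal, then $p$ forces $|\kappa|\leq\nu$.
\end{lemma}
\begin{proof}
Since $\kappa$ is regular, for each $q\leq p$ there is $\alpha_q<\nu$ such that the set $S_q$ of possible values of $\dot f(\alpha_q)$ below $q$ has size $\kappa$. There are at most $\kappa$ such sets, so by a recursion of length $\kappa$ we find $c:\kappa\to\kappa$ with $c[S_q]=\kappa$ for all $q\leq p$. Then $p$ forces that $c\circ\dot f$ is onto $\kappa$.
\end{proof}

\section{Predicting sequences of sets} \label{sec:prediction}

In this section we fix an infinite cardinal $\rho<\kappa$. A \emph{sequence} means a sequence $\vec r=\ap{r_\beta:\beta<\kappa}$ of subsets of $\rho$. We first describe a way of computing $r_\beta$ from $\vec r\res\beta$, and then use it to bound $2^\rho$.

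\begin{definition}
Let $\EEE\subseteq\PPP(\kappa)$, $X,Y\subseteq\kappa$ and $\beta<\kappa$, and let $\vec r$ be a sequence.
\begin{enumerate}
\item $\EEE$ \emph{reads $\vec r$ on $X$} if for all $\alpha\in X$ and $\nu<\rho$ there is $E\in\EEE$ such that $\alpha\in E$ and the truth value of ``$\nu\in r_\gamma$'' is the same for all $\gamma\in E\cap X$.
\item $Y$ \emph{approaches $\beta$} with respect to $\EEE$ if $E\cap E'\cap Y\cap\beta\neq\emptyset$ whenever $E,E'\in\EEE$ both contain $\beta$.
\item The \emph{prediction} of $(\EEE,Y)$ at $\beta$ is the set
\[
\pred(\EEE,Y,\vec r\res\beta)=\bp{\nu<\rho:~\exists E\in\EEE~\big(\beta\in E~\wedge~\forall\gamma\in E\cap Y\cap\beta~~\nu\in r_\gamma\big)}.
\]
\end{enumerate}
\end{definition}

Notice that the prediction depends only on $\EEE$, $Y$ and $\vec r\res\beta$. Notice also that if $\EEE$ reads $\vec r$ on $X$, it reads $\vec r$ on every subset of $X$.

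\begin{quote}
\begin{example}
Suppose that $\rho=\omega$ and $\EEE$ is a base for a topology on $\kappa$. Then $\EEE$ reads $\vec r$ on $X$ iff $\gamma\mapsto r_\gamma$ is continuous on $X$, and $Y$ approaches $\beta$ iff $\beta$ is in the closure of $Y\cap\beta$. In this case the next lemma says that a continuous function is determined by its values on a dense set.
\end{example}
\end{quote}

\begin{lemma}[Prediction] \label{lem:prediction}
Suppose that $\EEE$ reads $\vec r$ on $X$, that $\beta\in X$, and that $Y\subseteq X$ approaches $\beta$ with respect to $\EEE$. Then $r_\beta=\pred(\EEE,Y,\vec r\res\beta)$.
\end{lemma}
\begin{proof}
Fix $\nu<\rho$, and choose $E'\in\EEE$ containing $\beta$ such that the truth value of ``$\nu\in r_\gamma$'' is constant on $E'\cap X$. If $\nu\in r_\beta$, then $E'$ witnesses that $\nu$ belongs to the prediction. Conversely, suppose that $E$ witnesses that $\nu$ belongs to the prediction, and pick $\gamma\in E\cap E'\cap Y\cap\beta$. Then $\nu\in r_\gamma$ by the choice of $E$. Since $\gamma,\beta\in E'\cap X$, also $\nu\in r_\beta$.
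\end{proof}

\begin{lemma}[Evasion] \label{lem:evasion}
Let $\GGG$ be a set of fewer than $2^\rho$ pairs $(\EEE,Y)$. Then there is a sequence $\vec r$ which \emph{evades} $\GGG$, that is, $r_\beta\neq\pred(\EEE,Y,\vec r\res\beta)$ for all $(\EEE,Y)\in\GGG$ and all $\beta<\kappa$.
\end{lemma}
\begin{proof}
Choose $r_\beta$ by recursion on $\beta$. At each step at most $|\GGG|$ values are forbidden.
\end{proof}

Dense families read sequences in the following way. Let $\bp{D_\xi:\xi<\theta}$ be dense for an ideal $I$, and let $\vec r$ be a sequence. For $\nu<\rho$, let $T_\nu$ be the set of $\xi<\theta$ such that ``$\nu\in r_\gamma$'' has a constant truth value on $D_\xi\setminus N_{\nu,\xi}$ for some $N_{\nu,\xi}\in I$. Fix such sets $N_{\nu,\xi}\subseteq D_\xi$. Every positive set has a positive subset on which this truth value is constant, therefore
\begin{equation} \label{eq:dense}
\bp{D_\xi:\xi\in T_\nu}\text{ is dense for }I.
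\end{equation}
We keep this notation in the next two subsections.

\subsection{A bound from the cofinality} \label{ssec:cofinality}

\begin{theorem} \label{thm:cofinality}
Let $I$ be a normal $\kappa$-dense ideal on $\kappa$. Then $2^\rho\leq\cof(I)$ for all $\rho<\kappa$.
\end{theorem}
\begin{proof}
Let $\EEE=\bp{D_\xi:\xi<\kappa}$ be dense for $I$. By removing bounded sets we may assume that $\min D_\xi>\xi$. Let $\YYY\subseteq I^*$ witness the value of $\cof(I)$, and suppose that $|\YYY|<2^\rho$. By Lemma~\ref{lem:evasion} there is a sequence $\vec r$ evading $\bp{(\EEE,Y):Y\in\YYY}$.

For each $\nu<\rho$ the set $\bigcup_{\xi\in T_\nu}D_\xi$ is in $I^*$ by \eqref{eq:dense}. The set $\bigcup_{\xi\in T_\nu}N_{\nu,\xi}$ is a diagonal union, because $N_{\nu,\xi}\subseteq D_\xi$ lies above $\xi$, so it is in $I$. Hence
\[
X=\bigcap_{\nu<\rho}\Big(\bigcup_{\xi\in T_\nu}D_\xi~\setminus\bigcup_{\xi\in T_\nu}N_{\nu,\xi}\Big)\in I^*,
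\]
and $\EEE$ reads $\vec r$ on $X$. Choose $Y\in\YYY$ with $Y\subseteq X$.

There is a club of $\beta<\kappa$ such that, for all $\xi,\xi'<\beta$, the set $D_\xi\cap D_{\xi'}\cap Y$ is either empty or has an element below $\beta$. By normality we can take such a $\beta$ in $Y$. If $\beta\in D_\xi\cap D_{\xi'}$, then $\xi,\xi'<\beta$ and $D_\xi\cap D_{\xi'}\cap Y$ is not empty, since it contains $\beta$. Thus $Y$ approaches $\beta$. By Lemma~\ref{lem:prediction}, $r_\beta=\pred(\EEE,Y,\vec r\res\beta)$, contrary to the choice of $\vec r$.
\end{proof}

\subsection{A bound from the density} \label{ssec:density}

In general nothing bounds the cofinality of an ideal except $2^\kappa$. However, if a sequence is read by fewer than $\kappa$ sets, a small set $Y$ suffices in Lemma~\ref{lem:prediction}. We shall show that such a set can be found among few candidates.

\begin{definition}
Let $\mu\leq\theta$. A forcing has the \emph{$(\mu,\theta)$-covering property} if, in every generic extension by it, each function from an ordinal less than $\mu$ into $\theta$ has its range contained in a member of $([\theta]^{<\mu})^V$.
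\end{definition}

\begin{theorem} \label{thm:density}
Let $\mu$ be a regular uncountable cardinal with $\mu<\kappa\leq\theta$, and put $\lambda=\cf([\theta]^{<\mu})$. Let $I$ be a $\theta$-dense ideal on $\kappa$ whose forcing has the $(\mu,\theta)$-covering property. Then for every $\rho<\mu$:
\begin{enumerate}
\item $2^\rho\leq\lambda$;
\item if $G$ is generic for $I$, then $V[G]\models 2^\rho\leq|\lambda|$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\bp{D_\xi:\xi<\theta}$ be dense for $I$, and let $\CCC\subseteq[\theta]^{<\mu}$ be cofinal of size $\lambda$. Notice that $\lambda\geq\theta$. For $a\in\CCC$ put $\EEE_a=\bp{D_\zeta:\zeta\in a}$.

\medskip\noindent\emph{Step 1: for every sequence $\vec r$ there are $\xi<\theta$, $a\in\CCC$ and $X\subseteq D_\xi$ such that $D_\xi\setminus X\in I$ and $\EEE_a$ reads $\vec r$ on $X$.}

By \eqref{eq:dense}, a generic filter contains for each $\nu<\rho$ some $D_\zeta$ with $\zeta\in T_\nu$. By the covering property there are $\xi<\theta$ and $a\in\CCC$ such that $D_\xi$ forces that all these indices $\zeta$ can be chosen in $a$. Then $D_\xi\subseteq_I\bigcup_{\zeta\in a\cap T_\nu}D_\zeta$ for each $\nu$, since otherwise the difference would be a condition forcing the opposite. By $\kappa$-completeness the set
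\[
X=D_\xi\cap\bigcap_{\nu<\rho}\Big(\bigcup_{\zeta\in a\cap T_\nu}D_\zeta~\setminus\bigcup_{\zeta\in a\cap T_\nu}N_{\nu,\zeta}\Big)
\]
is as required.

\medskip\noindent\emph{Step 2: a long list of sequences.}

Suppose towards a contradiction that $2^\rho>\lambda$. By recursion on $i<\lambda^+$ we choose a sequence $\vec r^{\,i}$, a \emph{type} $t_i\in\theta\times\CCC$ and a set $X_i\subseteq\kappa$. At stage $i$, for each $t\in\theta\times\CCC$ let
\[
Z_{t,i}=\bigcap\bp{X_k:~k<i,~t_k=t},
\]
where the empty intersection is $\kappa$. The set
\[
\GGG_i=\bp{(\EEE_a,~b\cap Z_{(\xi,a),i}):~\xi<\theta,~a,b\in\CCC}
\]
has size at most $\lambda$. By Lemma~\ref{lem:evasion} we can choose $\vec r^{\,i}$ evading $\GGG_i$. We then choose $t_i=(\xi,a)$ and $X_i$ by applying Step~1 to $\vec r^{\,i}$.

\medskip\noindent\emph{Step 3: stabilization.}

There are only $\lambda$ types, so some type $t=(\xi,a)$ occurs $\lambda^+$ times. Let $\ap{i_\alpha:\alpha<\mu}$ enumerate its \emph{first} $\mu$ occurrences in increasing order, and put
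\[
X^*=\bigcap_{\alpha<\mu}X_{i_\alpha}.
\]
Since $\mu<\kappa$, we have $D_\xi\setminus X^*\in I$. In particular $X^*$ is unbounded in $\kappa$.

Choose one point from each non-empty set of the form $E\cap E'\cap X^*$ with $E,E'\in\EEE_a$, and let $Y_0$ be the set of chosen points. Then $|Y_0|<\mu$. Hence there are $b\in\CCC$ with $Y_0\subseteq b$, and $\beta\in X^*$ above all elements of $Y_0$.

The sets
\[
b\cap Z_{t,i_\alpha}=b\cap\bigcap_{\alpha'<\alpha}X_{i_{\alpha'}}\qquad(\alpha<\mu)
\]
form a decreasing sequence of subsets of $b$ with intersection $b\cap X^*$. Since $|b|<\mu$ and $\mu$ is regular, this sequence is eventually constant. So there is $\alpha<\mu$ such that, for $i=i_\alpha$,
\[
Y:=b\cap Z_{t,i}=b\cap X^*.
\]
The first description of $Y$ shows that $(\EEE_a,Y)\in\GGG_i$. The second shows that $Y_0\subseteq Y\subseteq X_i$. If $E,E'\in\EEE_a$ contain $\beta$, then $E\cap E'\cap X^*$ is not empty, so it meets $Y_0\subseteq Y\cap\beta$. Thus $Y$ approaches $\beta$ with respect to $\EEE_a$. Finally, $\beta\in X_i$ and $\EEE_a$ reads $\vec r^{\,i}$ on $X_i$. Lemma~\ref{lem:prediction} now gives
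\[
r^i_\beta=\pred(\EEE_a,Y,\vec r^{\,i}\res\beta),
\]
although $\vec r^{\,i}$ evades $\GGG_i$. This contradiction proves (1).

\medskip
For (2), let $\dot x$ name a subset $x$ of $\rho$ in $V[G]$. By the covering property there is $a\in\CCC$ such that each statement ``$\nu\in\dot x$'' is decided by some $D_\zeta\in G$ with $\zeta\in a$. Then
\[
x=\bp{\nu<\rho:~\exists\zeta~\big((\nu,\zeta)\in R~\wedge~D_\zeta\in G\big)},
\]
where $R=\bp{(\nu,\zeta)\in\rho\times a:D_\zeta\Vdash\nu\in\dot x}$ belongs to $V$. By (1), applied to all cardinals below $\mu$, there are at most $\lambda\cdot2^{<\mu}=\lambda$ possibilities for $R$.
\end{proof}

\section{Generic large cardinals and the continuum} \label{sec:applications}

We now apply the two bounds. Theorem~\ref{thm:cofinality} deals with the non-stationary ideal on $\omega_1$, and Theorem~\ref{thm:density} with ideals on larger cardinals.

\subsection{The non-stationary ideal on $\omega_1$} \label{ssec:ns}

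The proof of the next proposition is the argument by which Cummings and Shelah \cite{CS} compare eventual domination with domination on a club.

\begin{proposition} \label{prop:clubs}
If $\NS$ is $\aleph_2$-saturated, then $\cof(\NS)\leq\aleph_2$.
\end{proposition}
\begin{proof}
Let $f:\omega_1\to\omega_1$. By Theorem~\ref{thm:standard}, $f$ represents an ordinal below $\omega_2^V$ in every generic ultrapower by $\NS$. By saturation there are at most $\aleph_1$ possibilities for this ordinal, so they are all below some $\gamma<\omega_2$. Hence $f<f_\gamma$ on a club.

Fix a cofinal family $\CCC\subseteq[\omega_2]^{<\omega_1}$ of size $\aleph_2$. For $a\in\CCC$ and $\eta<\omega_1$ consider the club
\[
E_{a,\eta}=\bp{\delta<\omega_1:~\delta>\eta~\wedge~\forall\gamma\in a~~f_\gamma[\delta]\subseteq\delta}.
\]
We show that every club $C_0$ includes one of these $\aleph_2$ sets. By the first paragraph we can choose recursively ordinals $\gamma_n<\omega_2$ and clubs $C_{n+1}\subseteq C_n$ such that
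\[
\min(C_n\setminus(\beta+1))<f_{\gamma_n}(\beta)\qquad\text{for all }\beta\in C_{n+1}.
\]
Take $a\in\CCC$ containing all the $\gamma_n$, and let $\eta=\sup_n\min C_n$.

Suppose that $\delta\in E_{a,\eta}\setminus C_0$. Each $C_n$ is closed, meets $\delta$ and does not contain $\delta$. So $\beta_n=\max(C_n\cap\delta)$ exists. These ordinals are non-increasing, hence $\beta_n=\beta_{n+1}$ for some $n$. Then $\beta_n\in C_{n+1}$, and
\[
\min(C_n\setminus(\beta_n+1))<f_{\gamma_n}(\beta_n)<\delta.
\]
This contradicts the maximality of $\beta_n$.
\end{proof}

\begin{theorem} \label{thm:ns}
If $\NS$ is $\aleph_1$-dense, then $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$.
\end{theorem}
\begin{proof}
An $\aleph_1$-dense ideal is $\aleph_2$-saturated. By Theorem~\ref{thm:cofinality} and Proposition~\ref{prop:clubs},
\[
2^{\aleph_0}\leq\cof(\NS)\leq\aleph_2.
\]

It remains to see that $2^{\aleph_0}=2^{\aleph_1}$. This is known (see \cite{Shelah86} and \cite[Chp.~3]{Woodin}), and we recall the argument. Let $\bp{D_\xi:\xi<\omega_1}$ be dense for $\NS$. For $\beta<\omega_1$ and $s\subseteq\beta$, put $F(\beta,s)=1$ if $\beta\in D_\xi$ for some $\xi\in s$, and $F(\beta,s)=0$ otherwise. Given $g:\omega_1\to2$, let $S=\bp{\xi:D_\xi\subseteq_{\NS}g^{-1}[\bp{0}]}$. By normality and density, the diagonal union of the $D_\xi$ for $\xi\in S$ agrees with $g^{-1}[\bp{0}]$ on a club. That is, $F(\beta,S\cap\beta)\neq g(\beta)$ for club many $\beta$. So the weak diamond principle fails, whereas by \cite{DS} it follows from $2^{\aleph_0}<2^{\aleph_1}$.
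\end{proof}

The upper bound only requires $\NS$ to be saturated and some ideal to be dense.

\begin{corollary}
Suppose that $\NS$ is $\aleph_2$-saturated and $\omega_1$ is generically measurable via a forcing of size $\aleph_1$. Then $2^{\aleph_0}\leq\aleph_2$.
\end{corollary}
\begin{proof}
Let $J$ be a normal $\aleph_1$-dense ideal on $\omega_1$, given by Lemma~\ref{lem:derived}. Take a maximal family of stationary members of $J$ with pairwise non-stationary intersections. It has size at most $\aleph_1$, so its diagonal union $B$ is in $J$. By maximality, every member of $J$ is contained in $B$ modulo $\NS$. Hence $\cof(J)\leq\cof(\NS)\leq\aleph_2$, and Theorem~\ref{thm:cofinality} applies.
\end{proof}

\subsection{Successor cardinals} \label{ssec:successors}

\begin{theorem} \label{thm:successor}
Let $\kappa=\mu^+$ be generically measurable via a forcing of size $\kappa$. Then $\mu$ is regular and $2^{<\mu}=\mu$. Moreover, forcing with a $\kappa$-dense ideal on $\kappa$ adds no sequences of ordinals of length less than $\mu$.
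\end{theorem}
\begin{proof}
We may assume that $\mu$ is uncountable. By Lemma~\ref{lem:derived} there is a $\kappa$-dense ideal on $\kappa$. Let $I$ be any such ideal, with dense family $\bp{D_\xi:\xi<\kappa}$. Let $G$ be generic for $I$ and let $j:V\to M$ be the generic ultrapower.

In $M$ the ordinal $\mu=j(\mu)$ is a cardinal, and its successor is $j(\kappa)>\kappa$. By the closure of $M$, in $V[G]$ the ordinal $\mu$ is a cardinal and $|\kappa|=\mu$. Lemma~\ref{lem:collapse} then gives $\cf^{V[G]}(\kappa)=\mu$. In particular $\mu$ is regular in $V[G]$, hence in $V$.

Fix in $V$ surjections $e_\gamma:\mu\to\gamma$ for $0<\gamma<\kappa$. In $V$ as well as in $V[G]$, a subset of $\kappa$ of size less than $\mu$ is contained in some $\gamma<\kappa$, and therefore in $e_\gamma[\alpha]$ for some $\alpha<\mu$. So the forcing has the $(\mu,\kappa)$-covering property, and $\cf([\kappa]^{<\mu})=\kappa$.

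Let $\rho<\mu$. By Theorem~\ref{thm:density} with $\theta=\lambda=\kappa$, there are at most $|\kappa|$ subsets of $\rho$ in $V[G]$. If $2^\rho\geq\kappa$ held in $V$, then $M$ would contain a sequence of $j(\kappa)=(\kappa^+)^V$ distinct subsets of $\rho$. This is impossible, since $(\kappa^+)^V$ remains a cardinal in $V[G]$. Thus $2^\rho\leq\mu$.

For the last assertion, let $\dot s$ name a sequence of ordinals of length less than $\mu$. By covering, there is $a\in([\kappa]^{<\mu})^V$ such that the value of $\dot s$ can be computed from $\dot s$ and $\bp{\xi\in a:D_\xi\in G}$. A bijection in $V$ identifies the latter set with a subset of some $\sigma<\mu$, and this subset belongs to $M$ by closure. Since $2^\sigma<\kappa$, we have $\PPP^M(\sigma)=j(\PPP^V(\sigma))=\PPP^V(\sigma)$. So the sequence is in $V$.
\end{proof}

\begin{corollary} \label{cor:gch}
Let $\lambda$ be an infinite cardinal. If there is a $\lambda^{++}$-dense ideal on $\lambda^{++}$, then $2^\lambda=\lambda^+$. In particular:
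\begin{enumerate}
\item if $\omega_2$ is generically measurable via a forcing of size $\aleph_2$, then $\CH$ holds;
\item if every successor of a regular cardinal carries a dense ideal, then $\GCH$ holds.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:derived} and Theorem~\ref{thm:successor} with $\mu=\lambda^+$.
\end{proof}

Here a dense ideal on $\kappa$ means a $\kappa$-dense one. The hypothesis of (2) is consistent relative to large cardinals by \cite{EH}. Notice also that, by Theorem~\ref{thm:ns}, the $\aleph_1$-density of $\NS$ is incompatible with the existence of an $\aleph_2$-dense ideal on $\omega_2$. The same theorem shows that for $\mu=\omega$ the conclusion of Theorem~\ref{thm:successor} cannot be improved to $2^\mu=\mu^+$. The bound on the size of the forcing cannot be relaxed either.

\begin{quote}
\begin{example}
Let $I$ be an $\aleph_2$-dense ideal on $\omega_2$, and add $\aleph_2$ Cohen reals, so that $\CH$ fails. Since $j(\omega_2)=\omega_3^V$, the generic ultrapower by $I$ lifts to this extension once we add $\aleph_3$ further Cohen reals. Hence $\omega_2$ is generically measurable there via a forcing of size $\aleph_3$.
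\end{example}
\end{quote}

\subsection{Ideals with the countable chain condition} \label{ssec:ccc}

For a ccc ideal the covering property is automatic. To compute the cardinal $\lambda$ of Theorem~\ref{thm:density} we use the following result of Shelah, which is not needed elsewhere in the paper.

\begin{theorem}[see {\cite[\S542]{Fremlin}}] \label{thm:shelah}
If there is an $\aleph_1$-saturated ideal on $\kappa$, then $\cf([\kappa]^{<\mu})=\kappa$ for every regular uncountable $\mu<\kappa$.
\end{theorem}

\begin{theorem} \label{thm:ccc}
Let $\kappa\leq2^{\aleph_0}$, and let $I$ be an $\aleph_1$-saturated ideal on $\kappa$. Then $\pi(I)\geq\min(2^\kappa,\kappa^{+\omega})$.
\end{theorem}
\begin{proof}
Assume that $\pi(I)<\kappa^{+\omega}$, and let $\theta=\max(\pi(I),\kappa)$. By Ulam's theorem $\kappa$ is weakly inaccessible. Let $\mu<\kappa$ be regular and uncountable. The forcing with $I$ is ccc, so it has the $(\mu,\theta)$-covering property. By Theorem~\ref{thm:shelah} and induction on $n$, we have $\cf([\kappa^{+n}]^{<\mu})=\kappa^{+n}$ for all $n<\omega$. Thus Theorem~\ref{thm:density} applies with $\lambda=\theta$.

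It follows that $\kappa\leq2^\rho\leq\theta$ for all infinite $\rho<\kappa$. There are only finitely many cardinals in this interval, so $2^{<\kappa}=2^\rho$ for some such $\rho$. Let $G$ be generic for $I$, with generic ultrapower $j:V\to M$. By elementarity,
\[
M\models 2^\kappa\leq2^{<j(\kappa)}=2^\rho.
\]
Since $\PPP^V(\kappa)\subseteq M$, the second part of Theorem~\ref{thm:density} shows that $\PPP^V(\kappa)$ has size at most $\theta$ in $V[G]$. Cardinals are preserved, hence $2^\kappa\leq\theta$ in $V$. In particular $\theta>\kappa$, so $\pi(I)=\theta\geq2^\kappa$.
\end{proof}

\section{Conclusions and open problems} \label{sec:conclusions}

We have seen that generic embeddings added by a forcing of the least possible size determine the continuum function two steps below the critical point. One step below it, we obtained a bound only in terms of the cofinality of the ideal. This was enough for the non-stationary ideal, but it leaves the following case open.

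\begin{question}
Does an arbitrary $\aleph_1$-dense ideal on $\omega_1$ imply $2^{\aleph_0}\leq\aleph_2$?
\end{question}

By Theorem~\ref{thm:cofinality}, a normal counterexample must have cofinality at least $\aleph_3$. The proof of Theorem~\ref{thm:density} does not apply, since it intersects $\mu$ many large sets for an uncountable $\mu<\kappa$. The same difficulty arises at every successor cardinal.

\begin{question}
Does an $\aleph_2$-dense ideal on $\omega_2$ imply $2^{\aleph_1}\leq\aleph_3$?
\end{question}

Finally, Theorem~\ref{thm:successor} shows that the quotient by a dense ideal on $\mu^+$ has the same distributivity as the collapse of $\mu^+$ to $\mu$. It does not show that the two forcings coincide.

\begin{question}
If there is an $\aleph_2$-dense ideal on $\omega_2$, is there one whose quotient is forcing equivalent to $\Coll(\omega_1,\omega_2)$?
\end{question}

\begin{thebibliography}{99}

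\bibitem{AS} G. Audrito and S. Steila, \emph{Generic large cardinals and systems of filters}, J. Symb. Log. \textbf{82} (2017), 860--892.

\bibitem{CS} J. Cummings and S. Shelah, \emph{Cardinal invariants above the continuum}, Ann. Pure Appl. Logic \textbf{75} (1995), 251--268.

\bibitem{DS} K. J. Devlin and S. Shelah, \emph{A weak version of $\diamondsuit$ which follows from $2^{\aleph_0}<2^{\aleph_1}$}, Israel J. Math. \textbf{29} (1978), 239--247.

\bibitem{Eskew} M. Eskew, \emph{Dense ideals and cardinal arithmetic}, J. Symb. Log. \textbf{81} (2016), 789--813.

\bibitem{EH} M. Eskew and Y. Hayut, \emph{Dense ideals}, arXiv preprint, 2024.

\bibitem{Foreman} M. Foreman, \emph{Ideals and generic elementary embeddings}, Handbook of Set Theory, Springer, 2010, pp.~885--1147.

\bibitem{FMS} M. Foreman, M. Magidor and S. Shelah, \emph{Martin's maximum, saturated ideals, and non-regular ultrafilters. Part I}, Ann. of Math. \textbf{127} (1988), 1--47.

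\bibitem{Fremlin} D. H. Fremlin, \emph{Measure Theory, Vol.~5: Set-theoretic Measure Theory}, Torres Fremlin, 2008.

\bibitem{GS89} M. Gitik and S. Shelah, \emph{Forcings with ideals and simple forcing notions}, Israel J. Math. \textbf{68} (1989), 129--160.

\bibitem{GS93} M. Gitik and S. Shelah, \emph{More on simple forcing notions and forcings with ideals}, Ann. Pure Appl. Logic \textbf{59} (1993), 219--238.

\bibitem{Jech} T. Jech, \emph{Set Theory}, third millennium ed., Springer, 2003.

\bibitem{JP} T. Jech and K. Prikry, \emph{Ideals over uncountable sets: application of almost disjoint functions and generic ultrapowers}, Mem. Amer. Math. Soc. \textbf{18} (1979), no.~214.

\bibitem{Lietz} A. Lietz, \emph{Forcing ``$\mathrm{NS}_{\omega_1}$ is $\omega_1$-dense'' from large cardinals}, arXiv preprint, 2024.

\bibitem{MS} R. Mohammadpour and G. Sargsyan, \emph{Dense ideals in forcing extensions of Nairian models}, arXiv:2611.28226, 2026.

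\bibitem{Shelah86} S. Shelah, \emph{Around Classification Theory of Models}, Lecture Notes in Mathematics, vol.~1182, Springer, 1986.

\bibitem{Shelah94} S. Shelah, \emph{Cardinal Arithmetic}, Oxford Logic Guides, vol.~29, Oxford University Press, 1994.

\bibitem{Woodin} W. H. Woodin, \emph{The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}, second ed., de Gruyter, 2010.

\end{thebibliography}
\end{document}
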